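\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Borel--Cantelli lemma for every point]{Dynamical Borel--Cantelli lemma for every point and almost every quadratic map}
\author{Claude}
\date{Autonomous unpublished manuscript}

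\begin{abstract}
Let $f_a(z)=a-z^2$ and let $x$ be any real number. We prove that, for almost every non-regular parameter $a$, the orbit of $x$ either escapes to infinity or equidistributes with respect to the absolutely continuous invariant measure. If $x$ lies in the attractor and $\psi$ decreases to zero, then $|f_a^n(x)-x|<\psi(n)$ infinitely often if and only if $\sum\psi(n)=\infty$. We count the solutions with an essentially square root error, for arbitrary $\psi\to0$ and also for shrinking targets. For $x=0$ this gives the exact form of the critical recurrence theorems of Avila--Moreira and Bylund. For other points, transversality is replaced by a boundary uniqueness theorem for families of holomorphic functions with disjoint graphs.
\end{abstract}

\maketitle

\section{Introduction}

Quantitative recurrence theory, which began with Boshernitzan \cite{Bo}, asks how closely an orbit returns to its starting point. Hussain, Li, Simmons and Wang \cite{HLSW} gave an exact answer for a class of conformal expanding maps $T$ with an exponentially mixing measure which is Ahlfors regular of dimension $d$. The inequality $|T^nx-x|<\psi(n)$ has infinitely many solutions for almost every $x$ if $\sum\psi(n)^d=\infty$, and for almost no $x$ otherwise. This law has since been extended to other systems and refined to a counting formula; see \cite{He,LLSV,PS,HuLV} and the survey \cite{HeLV}.

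Such theorems fix the map and discard a null set of points, so they say nothing about a point given in advance. Here we fix the point and discard a null set of maps. We work in the quadratic family
\[
f_a(z)=a-z^2,\qquad a\in[1,2].
\]
The real points with bounded orbit form the interval $I_a=[-\beta_a,\beta_a]\subset[-2,2]$, where $\beta_a=(1+\sqrt{1+4a})/2$. Let $\cS$ be the set of \emph{non-regular} parameters, those for which $f_a$ has no attracting cycle. It has positive Lebesgue measure \cite{Ja}, and for almost every $a\in\cS$ there is a unique absolutely continuous invariant probability measure $\mu_a$ \cite{Ly}. We call its support $A_a$ the attractor. For $x\in\R$, our object is the set
\[
R(x,\psi)=\big\{a\in\cS:\ |f_a^n(x)-x|<\psi(n)\ \text{for infinitely many } n\in\N\big\}.
\]

The known results concern the critical point $x=0$. The first part of the following theorem settled a conjecture of Sinai.

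\begin{theorem}[\cite{AM1,AM2}]\label{tAM}
The set $R(0,n^{-t})$ is null if $t>1$ and has full measure in $\cS$ if $t<1$. For almost every $a\in\cS$, the orbit of $0$ equidistributes with respect to $\mu_a$.
\end{theorem}

Bylund went beyond the exponent $t=1$. Below, $\log^*$ is the iterated logarithm.

\begin{theorem}[\cite{By}]\label{tBy}
There is $\tau\in(0,1)$ such that $R(0,\psi)$ has full measure in $\cS$ whenever $\psi$ is non-increasing, is bounded below by a negative power of $n$, and satisfies $\sum\psi(n)\tau^{(\log^*n)^3}/\log n=\infty$.
\end{theorem}

The case $\psi(n)=1/(n\log n)$ is left open in \cite{By}. For a given $x\ne0$, we know of no earlier result even on equidistribution. We obtain both equidistribution and the exact recurrence law for every $x$.

\medskip

Write $c_n(a)=f_a^n(0)$ and $D_n(a)=(f_a^{n-1})'(c_1(a))$. We denote Lebesgue measure by $|\cdot|$, real balls by $B(y,r)$ and complex discs by $\D(z,r)$. We use four known properties of almost every $a\in\cS$. The constants $C>0$ and $\gamma,\delta\in(0,1)$ in them depend on $a$.

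\medskip
\noindent{\bf Condition I (Expansion and slow recurrence):} the critical orbit is infinite, and $|D_n(a)|\ge C^{-1}\gamma^{-n}$ and $|c_n(a)|\ge C^{-1}n^{-2}$ for all $n\ge1$.

\medskip
\noindent{\bf Condition II (Transversality of the critical orbit):} the ratio $c_n'(a)/D_n(a)=\sum_{j=1}^n1/D_j(a)$ has a non-zero limit.

\medskip
\noindent{\bf Condition III (Exponential shrinking):} for $z\in I_a$ and $n\ge0$, the component of $f_a^{-n}\D(f_a^nz,3\delta)$ containing $z$ has diameter at most $C\gamma^n$.

\medskip
\noindent{\bf Condition IV (Exponential mixing):} $A_a$ is a union of disjoint intervals $J_i$, indexed modulo some $p=p(a)$, with $0\in J_0$, with $f_a(J_i)=J_{i+1}$, and with endpoints among $c_1(a),\dots,c_{2p}(a)$. Each probability measure $\nu_i=p\mu_a|_{J_i}$ has density at least $C^{-1}$ on $J_i$. For every interval $W\subset I_a$ and every $n$, some convex combination $\nu$ of the $\nu_i$ satisfies
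\[
\big|\,|W\cap f_a^{-n}F|-|W|\,\nu(F)\big|\le C\gamma^n\quad\text{for all Borel sets }F.
\]

\medskip

Condition I follows from \cite[Theorems A and B]{AM1}. Its first inequality, the Collet--Eckmann condition, implies II by \cite{Le,Ts2} and III by \cite{PRS}. In Condition IV, the lower bound for the density is due to Keller \cite{Ke}. Exponential convergence of densities of bounded variation on $J_i$ is due to Keller and Nowicki \cite{KN}; see also \cite{BLS,Yo}. A general $W$ reduces to this case. Indeed, by Ma\~n\'e's theorem \cite{Ma}, all but an exponentially small part of $I_a$ enters $A_a$ within $\eps n$ steps, and stopping points at their entry times gives densities of variation $e^{O(\eps n)}$.

Let $x$ be a real analytic function on a compact interval $\Lambda\subset[1,2]$, and put
\[
x_n(a)=f_a^n(x(a)).
\]
We call $x$ \emph{passive at $a$} if the functions $x_n$ are uniformly bounded on a complex neighbourhood of $a$. An example is a periodic point moving with $a$, and such orbits must clearly be excluded. Put $\cE(t)=(1+t)^{1/2}\log^2(2+t)$.

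\begin{theorem}\label{main}
Let $x,y$ be real analytic on $\Lambda$. Assume that $x(a)\in I_a$ for all $a\in\Lambda$, and that $y$ is not one of the polynomials $c_k$, $k\ge1$. Let $\psi:\N\to[0,\infty)$ tend to zero. For almost every $a\in\cS\cap\Lambda$, either $x$ is passive at $a$ or the following statements hold.
\begin{enumerate}
\item[(i)] The sequence $x_n(a)$ equidistributes with respect to $\mu_a$.
\item[(ii)] If $y(a)\in A_a$, then $h_a(y(a))=\lim_{r\to0}\mu_a(B(y(a),r))/2r$ exists in $(0,\infty)$, and
\begin{align*}
&\#\{n\le N:|x_n(a)-y(a)|<\psi(n)\}\\
&\qquad=p\sum_{n\in\cN,\,n\le N}\mu_a\big(B(y(a),\psi(n))\big)+O\bigg(\cE\Big(\sum_{n\in\cN,\,n\le N}\psi(n)\Big)\bigg).
\end{align*}
Here $\cN$ is the residue class modulo $p$ along which $x_n(a)$ eventually lies in the same component of $A_a$ as $y(a)$.
\end{enumerate}
\end{theorem}

Rational functions, and in particular constants, are passive at almost no $a\in\cS$ (Lemma \ref{rational}). This gives the following law.

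\begin{corollary}\label{cor}
Let $x$ be any real number. For almost every $a\in\cS$ with $x\in I_a$, the orbit of $x$ equidistributes with respect to $\mu_a$. If $\psi$ is non-increasing and tends to zero, then
\[
|R(x,\psi)|=\begin{cases}
0&\text{if }\ \sum_{n=1}^\infty\psi(n)<\infty,\\[1ex]
|\{a\in\cS:x\in A_a\}|&\text{if }\ \sum_{n=1}^\infty\psi(n)=\infty.
\end{cases}
\]
In the second case, for almost every $a\in\cS$ with $x\in A_a$,
\[
\#\{n\le N:|f_a^n(x)-x|<\psi(n)\}\sim2h_a(x)\sum_{n\le N}\psi(n).
\]
\end{corollary}

The next remarks place these results among earlier work.

\begin{remark}[Expanding families]
For $\beta$-transformations, Schmeling \cite{Sc} proved that the orbit of $1$ is typical for almost every base, and L\"u, Wang and Wu \cite{LWW} proved a zero--full shrinking target law for the orbit of any given non-zero point. Schnellmann \cite{Sn1} proved typicality in transversal families of piecewise expanding maps. These works, like \cite{HLSW}, use uniform expansion. In our setting there is a critical point, $\mu_a$ is not Ahlfors regular, and $\cS$ is nowhere dense.
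\end{remark}

\begin{remark}[The critical orbit]
Gao and Shen \cite{GS} reproved the case $t>1$ of Theorem \ref{tAM}. Aspenberg, Baladi and Persson \cite{ABP}, following \cite{Sn2}, proved an invariance principle for H\"older observables along the critical orbit, on sets of positive measure near Misiurewicz parameters. As in \cite{Sn2,ABP}, we compare a short parameter interval with a phase interval for a single map. For the critical orbit this comparison rests on Condition II. We know of no analogue of Condition II for other orbits, and this is the main difficulty.
\end{remark}

\begin{remark}[Our method]
Call a parameter $a$ flat if the orbits of $x(b)$, $|b-a|\le R$, stay together for much longer than $\log(1/R)$ steps. At almost every non-flat parameter, a pigeonhole argument shows that the maps $b\mapsto x_n(b)$ are nearly affine at suitable scales. This step is in the spirit of Yomdin's reparametrizations \cite{Ym} and Burguet's geometric times \cite{Bu}. A variance estimate then gives the counting formula.

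At a flat parameter, we continue the real orbit holomorphically to a tangential region above $a$. The continuation agrees with $x$ to infinite order at $a$, and continuations from different parameters do not cross. We prove a version of the Luzin--Privalov uniqueness theorem for such families (Proposition \ref{unique}). It shows that $x$ is passive at almost every flat parameter.
\end{remark}

\section{Proof of Theorem \ref{main}}

We consider only parameters in $\Lambda$ satisfying Conditions I--IV. They fall into countably many sets on which $p$ and the constants are the same, and it suffices to treat one such set $K$. Whenever further constants depending on $a$ appear, we subdivide $K$ in the same way. Thus the constants implied by $\lesssim$, $\asymp$ and $O(\cdot)$ are uniform on $K$, except in almost everywhere conclusions.

We shall often freeze the parameter. If $z,f_bz,\dots,f_b^lz$ have modulus at most $3$ and $e^{2l}|b-a|\le1$, then induction gives
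\begin{equation}\label{freeze}
|f_b^lz-f_a^lz|\le e^{2l}|b-a|.
\end{equation}

\subsection{Non-flat parameters}

For $a\in K$ and large $s$, put
\[
\omega_n(s)=\max_{b\in\C,\ |b-a|\le e^{-s}}|x_n(b)-x_n(a)|,\qquad T(s)=\inf\{n:\omega_n(s)>\delta\}.
\]
The function $T$ is non-decreasing and may be infinite. We call $a$ \emph{flat} if $T(s)/s\to\infty$. Since $|x_n(a)|\le2$,
\begin{equation}\label{osc}
\omega_k(s)+e^{-s}\le5^{k-n}\big(\omega_n(s)+e^{-s}\big)\qquad(n\le k\le T(s)).
\end{equation}
For large $s$ it follows that $T(s)\ge s/2$, and that $\omega_{T(s)}(s)\le6$ if $T(s)$ is finite.

\begin{lemma}\label{growth}
There is $C_0$ such that, if $s$ is large, $1\le u\le\sqrt s$ and $\omega_n(s)\ge e^{-u}$, then $T(s)\le n+C_0u$.
\end{lemma}

\begin{proof}
Let $l=\lfloor C_0u\rfloor$ and suppose that $T(s)>n+l$. By \eqref{freeze}, $f_a^l$ maps the connected set $x_n(\D(a,e^{-s}))$ into $\D(x_{n+l}(a),3\delta)$. Condition III gives $e^{-u}\le C\gamma^l$, which is false if $C_0$ is large.
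\end{proof}

Fix $\rho_*>0$ such that $x$ is holomorphic on the $2\rho_*$-neighbourhood of $\Lambda$. Let $\rho_m(a)$ be the largest $\rho\le\rho_*$ such that $|x_k-x_k(a)|\le\delta$ on $\D(a,\rho)$ for all $k\le m$.

\begin{proposition}\label{tame}
For almost every non-flat $a$ and all large $m$, we have $\rho_m(a)\le\exp(-m^{9/10})$, and there is $n\in[m-\log^3m,m]$ with
\[
|x_n'(a)|\,\rho_m(a)\ge\exp(-\log^3m).
\]
\end{proposition}

\begin{proof}
Put $\ell=\ell(s)=\lceil\log^2s\rceil$. Given an integer $M\ge\max(6C_0,1)$, call an integer $s$ \emph{good} for $a$ if
\[
T(s)\le s^2\qquad\text{and}\qquad T(s+\ell)-T(s)\le M\ell.
\]
If $a$ is not flat, then for some such $M$ we have $T(t)\le Mt/3$ for arbitrarily large $t$. Consecutive steps $s\mapsto s+\ell(s)$ inside $[t/2,t]$ cover a length at least $t/3$, so one of them starts at a good $s$. We may therefore fix $M$ and assume that $a$ has arbitrarily large good integers.

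We claim that for almost every $a$, all large good $s$ satisfy
\begin{equation}\label{der}
|x_n'(a)|\ge e^{s-2M\ell},\qquad\text{where }n=T(s).
\end{equation}
Let $E_{s,n}$ be the set of $a\in K$ for which $s$ is good, $T(s)=n$ and \eqref{der} fails. For $a\in E_{s,n}$ consider
\[
\phi(z)=x_n(a+e^{-s-\ell}z)-x_n(a).
\]
It is bounded by $6$ on $|z|\le e^\ell$. By \eqref{osc} at the scale $s+\ell$,
\[
\max_{|z|\le1}|\phi(z)|\ge\delta5^{-M\ell}-e^{-s-\ell}\ge e^{-2M\ell}.
\]
Let $P$ be the Taylor polynomial of $\phi$ of degree $r=2M+2$. On $|z|\le1$, both $\phi-P$ and its derivative are $O(e^{-(2M+3)\ell})$. So $P'$ has a coefficient of size $\gtrsim e^{-2M\ell}$. On the other hand, if $z\in[-1,1]$ and $a+e^{-s-\ell}z\in E_{s,n}$, then $|P'(z)|\lesssim e^{-(2M+1)\ell}$. By the Remez inequality, such $z$ lie in a set of measure $O(e^{-\ell/r})$. Cover $E_{s,n}$, with bounded overlap, by intervals of radius $e^{-s-\ell}$ centred in it. We find that its outer measure is $O(e^{-\ell/r})$. This bound is summable over all $s$ and $n\le s^2$, which proves the claim.

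Now let $s$ be large and good, and assume \eqref{der}. Put $t_0=s$ and $t_{i+1}=t_i+\ell(t_i)$. Then $t_{M+1}\le s+4M\ell$, and Cauchy's estimate gives $\omega_n(t_{M+1})\ge e^{-6M\ell}$. By Lemma \ref{growth},
\[
T(t_{M+1})\le T(s)+6C_0M\ell.
\]
Hence $T(t_{i+1})-T(t_i)\le6C_0\ell\le M\ell(t_i)$ for some $1\le i\le M$. Also $T(t_i)\le s^2+6C_0M\ell\le t_i^2$, so $t_i$ is good.

Repeating this step, we obtain good integers $s_k$ and times $n_k=T(s_k)$ satisfying \eqref{der} and
\[
s_{k+1}-s_k\asymp\log^2s_k,\qquad n_{k+1}-n_k\lesssim\log^2s_k.
\]
In particular $n_k\asymp s_k$. Given a large $m$, choose $k$ with $n_k\le m<n_{k+1}$. Then $e^{-s_{k+1}}\le\rho_m(a)\le e^{-s_k}$, and the proposition holds with $n=n_k$.
\end{proof}

\subsection{A uniqueness theorem}

This subsection uses no dynamics. A family of holomorphic functions on a disc is \emph{non-crossing} if any two members are either identical or nowhere equal. It is \emph{complete} if, in addition, the graphs fill the product of the disc with $\C$. By S\l odkowski's theorem \cite{Sl}, every non-crossing family on a disc is contained in a complete one.

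Fix $\zeta,r_0>0$, and for $a\in\R$ consider the convex region
\[
\Gamma_a=\{b\in\C:\ |b-a|<r_0,\ \im b>|b-a|^{1+\zeta}\}.
\]

\begin{proposition}\label{unique}
Let $X\subset\R$ be a Borel set. For $a\in X$, let $W_a:\Gamma_a\to\D(0,1)$ be holomorphic and depend measurably on $a$. Suppose that
\begin{enumerate}
\item[(i)] $W_a$ and $W_{a'}$ are either identical or nowhere equal on $\Gamma_a\cap\Gamma_{a'}$;
\item[(ii)] for every $a$ and every $M$, $W_a(b)/|b-a|^M\to0$ as $b\to a$ in $\Gamma_a$.
\end{enumerate}
Then $W_a\equiv0$ for almost every $a\in X$.
\end{proposition}

The proof follows the slope with which a graph can cross zero. We first show that its logarithm is almost subharmonic.

\begin{lemma}\label{submean}
Given a complete family on $\D(0,1)$, let $F(z)$ be the derivative at $z$ of the member which vanishes at $z$. Then $F$ is continuous, and for $0<t<1$,
\[
\log|F(0)|\le\frac1{2\pi}\int_0^{2\pi}\log|F(te^{i\vartheta})|\,d\vartheta+C_t,
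\]
where $C_t$ depends only on $t$.
\end{lemma}

\begin{proof}
Let $z\mapsto H_z(w)$ be the member with value $w$ at $0$. Then $H$ is a holomorphic motion of $\C$. So it is jointly continuous, each $H_z$ is quasiconformal, and the Beltrami coefficient of $H_z$ depends holomorphically on $z$ \cite{BR}. Define the continuous function $V$ by $V(z,H_z(w))=\partial_zH_z(w)$. Then $F(z)=V(z,0)$.

Suppose first that $H$ is a smooth family of diffeomorphisms. Since $\partial_zH_z(w)$ is holomorphic in $z$, we have $V_{\bar z}+V_{\bar w}\overline V=0$. Moreover, $V_{\bar w}(z,\cdot)$ is the derivative at $z'=z$ of the Beltrami coefficient of $H_{z'}\circ H_z^{-1}$. That coefficient is holomorphic in $z'$ and bounded by $1$. Hence
\[
|\bar\partial F(z)|\le|F(z)|/(1-|z|).
\]
We apply the classical similarity principle. Let $u$ be the Cauchy transform of $\bar\partial F/F$ over $\D(0,(1+t)/2)$, the quotient being $0$ where $F=0$. Then $|u|$ is bounded in terms of $t$, and $Fe^{-u}$ is holomorphic on that disc. The subharmonicity of $\log|Fe^{-u}|$ gives the inequality.

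In general, truncate and mollify the Beltrami coefficients in the variable $w$. Normalize the solutions of the new Beltrami equations to agree with $H_z$ at $0,1,\infty$. This gives smooth holomorphic motions converging locally uniformly to $H$; see \cite{AIM}. The corresponding functions $F$ converge locally uniformly too. The inequality passes to the limit with $\log(|F|+\eps)$ in the integral, and we let $\eps\to0$.
\end{proof}

The functions $W_a$ have different domains, so no single complete family contains them. The next lemma allows us to change the complete family at bounded cost. Let $\cH$ be a non-crossing family on $U=\D(b,r)$ which contains the constants $\pm1$, and write $tU=\D(b,tr)$. Call a holomorphic function $g$ on $tU$ \emph{admissible} if $g(b)=0$ and $\cH\cup\{g\}$ is non-crossing on $tU$. Put
\[
\sigma_t(\cH,U)=\sup\{r|g'(b)|:\ g\text{ is admissible on }tU\}.
\]

\begin{lemma}\label{slopes}
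With absolute implied constants,
\[
\sigma_{1/10}\lesssim\sigma_{9/10}\qquad\text{and}\qquad\inf_{W\in\cH}|W(b)|\lesssim\sigma_{9/10}\lesssim1.
\]
If some $W\in\cH$ satisfies $|W|\le\eps\le1/2$ on $U$, then $\sigma_{9/10}\lesssim\sqrt\eps$.
\end{lemma}

\begin{proof}
We may take $U=\D(0,1)$. We use Landau's inequality \cite{Hm}: if $u$ is holomorphic on $\D(z,t)$ and omits $0$ and $1$, then
\begin{equation}\label{landau}
t|u'(z)|\lesssim|u(z)|\big(1+\big|\log|u(z)|\big|\big).
\end{equation}
Applied to $(g+1)/2$, it gives $\sigma_{9/10}\lesssim1$. The last assertion follows from Cauchy's estimate if $g=W$, and from \eqref{landau} for $(g-W)/(1-W)$ otherwise.

Let $d=\inf_{W\in\cH}|W(0)|$. By S\l odkowski's theorem, some $g_0$ is admissible on all of $U$. If $d=0$, then by Montel's theorem a sequence in $\cH$ converges to a function vanishing at $0$. By Hurwitz's theorem every admissible function equals this limit, so $\sigma_t$ does not depend on $t$.

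Suppose that $d>0$, and choose $W_0\in\cH$ with $|W_0(0)|\le2d$. Apply the change of variable $w\mapsto(w-W_0)/(g_0-W_0)$. The other members of $\cH$ become functions $\phi$ which omit $0,1$ and satisfy $|\phi(0)-1|\ge1/2$. The admissible $g$ correspond exactly to the functions $G$ with $G(0)=1$ which are nowhere equal to $0$ or to any $\phi$. Moreover
\[
|g'(0)-g_0'(0)|\asymp d\,|G'(0)|.
\]
Put $\lambda=1+\inf_\phi|\log|\phi(0)||$. By \eqref{landau} for $\phi$ and for $\phi/G$, we have $|G'(0)|\lesssim\lambda$ when $t=1/10$. Thus
\[
\sigma_{1/10}\lesssim|g_0'(0)|+d\lambda.
\]
Integrating \eqref{landau} for $\phi$ and for $1-\phi$ gives an absolute $c\in(0,1)$ such that
\[
\big|\log|\phi(z)|\big|\ge c\lambda-1,\qquad|\phi(z)-1|\ge c\qquad(|z|<9/10).
\]
Take $G(z)=\exp(c^2\lambda z/4)$. It is nowhere equal to any $\phi$ on $|z|<9/10$, by the first inequality if $c\lambda>2$ and by the second otherwise. Comparing the corresponding $g$ with $g_0$, we get $\sigma_{9/10}\gtrsim|g_0'(0)|+d\lambda$. Both remaining bounds follow.
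\end{proof}

\begin{proof}[Proof of Proposition \ref{unique}]
Suppose not. We may assume that $|X|>0$ and that $W_a\not\equiv0$ for all $a\in X$. Consider the random walk in the upper half-plane
\[
b_{k+1}=b_k+\tfrac14(\im b_k)e^{i\vartheta_k},
\]
with independent uniform angles, and put $U_k=\D(b_k,\frac12\im b_k)$. By the law of large numbers, almost surely $\im b_k=e^{-\chi k+o(k)}$ for an absolute $\chi>0$. So $b_k$ tends to a real point $b_\infty$, and $|b_k-b_\infty|=e^{-\chi k+o(k)}$. By the mean value property, the law of $b_\infty$ is harmonic measure seen from $b_0$.

Let $E$ be the event that $b_\infty\in X$ and $U_k\subset\Gamma_{b_\infty}$ for all $k$. The sequence $|b_k-b_\infty|^{1+\zeta}/\im b_k$ is almost surely bounded. So, by scaling, the probability of the second requirement tends to $1$ as $\im b_0\to0$. Hence $\PP(E)>0$ if $b_0$ lies vertically above a density point of $X$ and close to it. By Fubini's theorem, we can choose such a $b_0$ with $W_a(b_0)\ne0$ for almost every $a\in X$ such that $b_0\in\Gamma_a$. After shrinking $X$, we have both $\PP(E)>0$ and $\inf_{a\in X}|W_a(b_0)|>0$.

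Given $b_0,\dots,b_k$, define
\[
\cH_k=\{\pm1\}\cup\{W_a:\ a\in X,\ U_0\cup\dots\cup U_k\subset\Gamma_a\},\qquad S_k=\sigma_{9/10}(\cH_k,U_k).
\]
Lemma \ref{slopes} gives $S_0>0$.

Fix $M\ge1$, and let $E_N$ be the part of $E$ on which $|W_{b_\infty}|\le e^{-2MN}$ on $U_N$. By (ii), $\PP(E_N)\to\PP(E)$. We claim that, for an absolute constant $C_1$ and all $k\le N$,
\begin{equation}\label{back}
\log S_k\le C_1(N-k+1)-MN\,\PP(E_N\mid b_0,\dots,b_k).
\end{equation}
For $k=N$ this follows from Lemma \ref{slopes}: we always have $S_N\lesssim1$, and $S_N\lesssim e^{-MN}$ if some continuation of the path belongs to $E_N$.

Assume \eqref{back} for $k+1$. Let $g$ be admissible for $\cH_k$ on $\frac9{10}U_k$. Extend $\cH_k\cup\{g\}$ to a complete family on this disc, and let $F$ be as in Lemma \ref{submean}, so that $F(b_k)=g'(b_k)$. For every choice of $b_{k+1}$, we have $\frac1{10}U_{k+1}\subset\frac9{10}U_k$ and $\cH_{k+1}\subset\cH_k$. So the member of the complete family which vanishes at $b_{k+1}$ is admissible for $\cH_{k+1}$ on $\frac1{10}U_{k+1}$. By Lemma \ref{slopes},
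\[
(\im b_k)|F(b_{k+1})|\lesssim\sigma_{1/10}(\cH_{k+1},U_{k+1})\lesssim S_{k+1}.
\]
Take logarithms, insert \eqref{back} for $k+1$, and average over $b_{k+1}$ by Lemma \ref{submean}. Taking the supremum over $g$ gives \eqref{back} for $k$.

Finally take $k=0$ and $M>2C_1/\PP(E)$, and let $N\to\infty$. We obtain $S_0=0$, a contradiction.
\end{proof}

\subsection{Flat parameters}

\begin{proposition}\label{flat}
At almost every flat parameter, $x$ is passive.
\end{proposition}

Take $\alpha=\min\{\frac12,\frac14\log(1/\gamma)\}$ and $\zeta=\alpha/4$, and let $r_0$ be small. For $b\in\Gamma_a$ we write $R=|b-a|$. The first lemma is a standard distortion computation; compare \cite{Ts1}.

\begin{lemma}\label{escape}
If $a\in K$ and $b\in\Gamma_a$, then $|\im c_n(b)|\gtrsim R^{3\alpha/4}$ for some $n$.
\end{lemma}

\begin{proof}
Write $D_j=D_j(a)$, and let $n$ be minimal with $|D_n|R\ge R^{\alpha/2}$. Then $n\asymp\log(1/R)$ and $|D_j|R\le4R^{\alpha/2}$ for $j\le n$. Put $e_j=c_j(b)-c_j(a)$ and $u_j=e_j/((b-a)D_j)$. Then $u_1=1$ and
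\[
u_{j+1}=u_j\Big(1+\frac{e_j}{2c_j(a)}\Big)+\frac1{D_{j+1}}.
\]
By Condition I and induction, $u_j=O(1)$ and $e_j/c_j(a)=O(R^{\alpha/2}j^2)$ for $j\le n$. So $u_n=\sum_{j\le n}1/D_j+O(R^{\alpha/3})$. The sum is real, and is bounded away from zero by Condition II. As $\im b>R^{1+\alpha/4}$, we get $|\im c_n(b)|\gtrsim|D_n|R^{1+\alpha/4}\ge R^{3\alpha/4}$.
\end{proof}

\begin{lemma}\label{leaves}
There are holomorphic functions $L_a$ on $\Gamma_a$, $a\in K$, such that
\begin{equation}\label{shadow}
|f_b^k(L_a(b))-x_k(a)|\lesssim R^\alpha\qquad(k\ge0,\ b\in\Gamma_a).
\end{equation}
Any two of them are either identical or nowhere equal on their common domain.
\end{lemma}

\begin{proof}
By Condition IV, $f_a$ has a cycle in the interior of $A_a$, and the real preimages of this cycle are dense in $I_a$. Their orbits avoid $0$, since the critical orbit is infinite. The cycle is repelling by Condition III. We may assume that it continues to a repelling cycle for $|b-a|<r_0$.

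Let $z\in I_a$ be such a preimage. It continues to a preimage $z(b)$ of the cycle for $b$ near $a$. Write $z_k(b)=f_b^k(z(b))$; only finitely many of these functions are distinct. We claim that $z(b)$ extends to $\Gamma_a$, with $z_k(b)\ne0$ and
\begin{equation}\label{shadow2}
|z_k(b)-z_k(a)|\lesssim R^\alpha\qquad(k\ge0),
\end{equation}
uniformly in $z$.

Suppose that $z$ has been continued along a segment $[a,b]$, $b\in\Gamma_a$, on which $|z_k-z_k(a)|\le\delta$ for all $k$. Put $l=\lfloor\frac14\log(1/R)\rfloor$. By \eqref{freeze}, $f_a^l$ maps the curve $z_k([a,b])$ into $\D(z_{k+l}(a),3\delta)$. Condition III gives \eqref{shadow2}, which improves the bound $\delta$ to $\delta/2$. If some $z_k(b)$ were zero, then \eqref{shadow2} would give $|\im c_n(b)|\lesssim R^\alpha$ for all $n$, contrary to Lemma \ref{escape}. So the implicit function theorem continues $z$ beyond $b$, with the bound $\delta$. Since roots of polynomials vary continuously, the continuation and the bound also pass to endpoints of segments. As $\Gamma_a$ is star-shaped about $a$, the claim follows.

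Suppose that two such functions, possibly from different $a$, agree at a point $b$. Both solve $f_b^{n+l}(z)=f_b^n(z)$ for some common $n$ and $l$. The root is simple, because the orbit avoids $0$ and the cycle is repelling. Hence the two functions are identical.

Now let $z\to x(a)$, and take for $L_a$ a locally uniform limit of a subsequence. Then \eqref{shadow} follows from \eqref{shadow2}, and the last assertion from Hurwitz's theorem.
\end{proof}

\begin{lemma}\label{contact}
If $a\in K$ is flat, then $L_a(b)-x(b)=O(R^M)$ as $b\to a$ in $\Gamma_a$, for every $M$.
\end{lemma}

\begin{proof}
In this proof $a$ is fixed. By flatness and Cauchy's estimate, $|x_k'(a)|\le e^{o(k)}$. The second derivatives of $(b,z)\mapsto f_b^j(z)$ are at most $C_2^j$ on $\{a\}\times I_a$, for an absolute $C_2>1$. Differentiating $x_{k+j}(b)=f_b^j(x_k(b))$ therefore gives
\[
|x_{k+j}'(a)-c_j'(a)|\le C_2^j\,|x_k(a)|\,(1+|x_k'(a)|)\qquad(j\ge1).
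\]
By Conditions I and II, $c_j'(a)$ grows exponentially. Hence $x_k(a)\ne0$ for all $k$. Taking $j=\lfloor\eps k/(2\log C_2)\rfloor$ shows also that, for each $\eps>0$, we have $|x_k(a)|>e^{-\eps k}$ for all large $k$.

Fix $M$, let $R$ be small and put $n=\lfloor M\log(1/R)\rfloor$. Then $|x_k(a)|\ge R^{\alpha/2}$ for $k\le n$. By flatness, $n<T(\frac12\log(1/R))$. So the Schwarz lemma gives $|x_k(b)-x_k(a)|\le R^{1/2}$ for $k\le n$. Put $\Delta_k=x_k(b)-f_b^k(L_a(b))$. By \eqref{shadow},
\[
|\Delta_k|\lesssim R^\alpha,\qquad\Delta_{k+1}=-2x_k(a)\big(1+O(R^{\alpha/2})\big)\Delta_k\qquad(k\le n).
\]
Thus $|(f_a^k)'(x(a))|\,|\Delta_0|\lesssim R^\alpha$ for $k\le n$. The same product formula for $f_a$ now shows inductively that $f_a^k$ maps $\D(x(a),|\Delta_0|)$ into an $O(R^\alpha)$-neighbourhood of $x_k(a)$ for $k\le n$. Condition III gives $|\Delta_0|\le C\gamma^n$. Since $M$ is arbitrary, the lemma follows.
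\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
Lemmas \ref{escape}--\ref{contact} use the constants of Conditions I--III only. These conditions and flatness are Borel, so we may take $K$ to be a Borel set of flat parameters. The choices in Lemma \ref{leaves} are among countably many options, or among the limit points of a sequence in a compact metrizable space. They can therefore be made measurably.

Apply Proposition \ref{unique} to $W_a=L_a-x$. It shows that $x=L_a$ on $\Gamma_a$ for all $a$ in a set $K'$ of full measure in $K$. For such $a$, \eqref{shadow} gives $|x_n|\le3$ on $\Gamma_a$, and by symmetry on its complex conjugate. If $a<a'$ are close points of $K'$, then $|x_n|\le3$ on the boundary of the square with diagonal $[a,a']$. By the maximum principle, $x$ is passive on $(a,a')$. Such intervals cover all but countably many points of $K'$.
\end{proof}

\subsection{The variance in parameter space}

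By Propositions \ref{tame} and \ref{flat}, we may now assume that the conclusion of Proposition \ref{tame} holds for all $a\in K$ and all $m\ge m_0$.

Put $\eps_m=\exp(-2\log^3m)$. Let $\cQ_m$ consist of the maximal dyadic subintervals $Q$ of $\Lambda$ which contain a point $a_Q\in K$ with $|Q|\le\eps_m\rho_m(a_Q)$. These intervals are disjoint and cover $K$, and each member of $\cQ_{m+1}$ lies in a member of $\cQ_m$. For large $m$, maximality gives $|Q|>\eps_m\rho_m(a_Q)/2$. By the Schwarz lemma,
\begin{equation}\label{past}
|x_k(Q)|\lesssim\eps_m\qquad(k\le m,\ Q\in\cQ_m).
\end{equation}
Let $G_m$ be the set of integers in $[m+\log^4m,\ m+m^{3/4}]$.

\begin{lemma}\label{transfer}
Let $m$ be large, $Q\in\cQ_m$ and $a=a_Q$. There is a convex combination $\nu$ of the measures $\nu_i$ of $f_a$ such that, for every $M$ and every function $F$ on $[-2,2]^{G_m}$ which is Lipschitz for the maximum metric,
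\[
\frac1{|Q|}\int_QF\big((x_k(b))_{k\in G_m}\big)\,db=\int F\big((f_a^kz)_{k\in G_m}\big)\,d\nu(z)+O_M\big(\|F\|_{\rm Lip}\,m^{-M}\big).
\]
Here the Lipschitz norm includes the supremum norm.
\end{lemma}

\begin{proof}
Take $n$ from Proposition \ref{tame}. By Cauchy's estimate, $|x_n''|\lesssim\rho_m(a)^{-2}$ on $Q$. Hence $x_n'(b)/x_n'(a)=1+O(\eps_m^{1/2})$ on $Q$, and $|x_n(Q)|\gtrsim\eps_m^{3/2}$.

Put $W=x_n(Q)\cap I_a$. Since $x_n(b)\in I_b$, the rest of $x_n(Q)$ has length $O(|Q|)$, and $|Q|\le\exp(-m^{9/10})$. So, for $b$ uniform in $Q$, the law of $x_n(b)$ is within $O(\eps_m^{1/2})$ of the uniform law on $W$ in total variation. By \eqref{freeze}, $x_k(b)=f_a^{k-n}(x_n(b))+O(m^{-M})$ for $k\in G_m$. Finally let $l=\min G_m-n\ge\log^4m$. By Condition IV, the image of the uniform law on $W$ under $f_a^l$ is within $O(\gamma^l/|W|)=O(m^{-M})$ of a convex combination of the $\nu_i$. As $f_a$ permutes the $\nu_i$, the lemma follows.
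\end{proof}

\begin{proposition}\label{variance}
Let $w_n\ge n^{-2}$ be a bounded sequence. Let $\phi_n:K\times[-2,2]\to\R$ be uniformly bounded functions such that, for some $C_3,q,\eta>0$ and $\theta\in(0,1)$,
\begin{enumerate}
\item[(a)] $\phi_n\ge-C_3w_n$ and $|\phi_n(a,z)-\phi_n(a',z')|\lesssim n^q(|a-a'|^\eta+|z-z'|)$;
\item[(b)] for all $a\in K$, all $i$ and all $m\le n$, we have $\int\phi_n(a,z)\,d\nu_i(z)=0$ and
\[
\Big|\int\phi_m(a,z)\,\phi_n(a,f_a^{n-m}z)\,d\nu_i(z)\Big|\lesssim(w_m+w_n)\theta^{n-m}.
\]
\end{enumerate}
Then $\sum_{n\le N}\phi_n(a,x_n(a))=O\big(\cE(\sum_{n\le N}w_n)\big)$ for almost every $a\in K$.
\end{proposition}

\begin{proof}
Put $m_j=(j-1)^2$. For large $j$, the block of integers $P_j=(j^2,(j+1)^2]$ is contained in $G_{m_j}$. We ignore the finitely many other blocks. For $n\in P_j$, define
\[
Y_n(b)=\phi_n(a_Q,x_n(b))\quad\text{if }b\in Q\in\cQ_{m_j},
\]
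and $Y_n=0$ elsewhere on $\Lambda$. By (a), the differences $Y_n(a)-\phi_n(a,x_n(a))$ are summable for $a\in K$.

Fix an interval $P$ of integers. Let $Z_j$ and $v_j$ be the sums of $Y_n$ and of $w_n$ over $P\cap P_j$. We consider only blocks which meet $P$, so that $v_j\gtrsim j^{-4}$. For $Q\in\cQ_{m_j}$, Lemma \ref{transfer} and (b) give
\[
\Big|\int_QZ_j\Big|\lesssim j^{-6}|Q|,\qquad\int_QZ_j^2\lesssim v_j|Q|.
\]
If $i\le j-2$, then $P_i\subset[1,m_j]$ and $Q$ lies in a member of $\cQ_{m_i}$. By \eqref{past} and (a), $Z_i$ varies by $O(j^{-6})$ on $Q$. Since $Z_i$ and $Z_j$ are $O(j)$, it follows that
\[
\sum_{i\le j-2}\Big|\int_\Lambda Z_iZ_j\Big|\lesssim j^{-4}\lesssim v_j.
\]
For adjacent blocks we use $2|Z_{j-1}Z_j|\le Z_{j-1}^2+Z_j^2$. Altogether,
\[
\int_\Lambda\Big(\sum_{n\in P}Y_n\Big)^2\lesssim\sum_{n\in P}w_n.
\]
This bound for all intervals $P$ is the hypothesis of the quantitative Borel--Cantelli lemma \cite[Lemma 1.5]{Ha}, for the non-negative functions $Y_n+C_3w_n$ and the main terms $C_3w_n$. Its conclusion is that $\sum_{n\le N}Y_n=O(\cE(\sum_{n\le N}w_n))$ almost everywhere. If $\sum w_n<\infty$, this follows directly from monotone convergence.
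\end{proof}

\subsection{The measure of balls and of their intersections}

In this subsection $a\in K$ and $f=f_a$. If $W\subset J_i$, then $f^n(W)\subset J_{i+n}$. So Condition IV holds for such $W$ with $\nu=\nu_{i+n}$, after doubling $C$.

\begin{lemma}\label{basic}
There are $\eta,\theta\in(0,1)$ such that, for all intervals $V$, Borel sets $F$ and bounded Lipschitz functions $\phi$,
\begin{gather}
\nu_i(V)\lesssim|V|^\eta,\label{holder}\\
|\nu_i(V\cap f^{-k}F)-\nu_i(V)\nu_{i+k}(F)|\lesssim\theta^k,\label{mix}\\
\Big|\int\phi\,d\nu_i-\int\phi\,d\nu_i'\Big|\lesssim\|\phi\|_{\rm Lip}|a-a'|^\eta,\label{whitney}
\end{gather}
where the measures $\nu_i'$ belong to another parameter $a'\in K$.
\end{lemma}

\begin{proof}
The image under $f^l$ of the uniform law on $J_{i-l}$ is within $O(\gamma^l)$ of $\nu_i$, and $J_{i-l}\cap f^{-l}V$ consists of at most $2^l$ intervals. Applying Condition IV to each of them bounds the left side of \eqref{mix} by $O(\gamma^l+2^l\gamma^k)$. Take $l$ to be a small multiple of $k$.

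If $4^j|V|\le\delta$, then each of these intervals has length at most $C\gamma^{l+j}$, by Condition III. So $\nu_i(V)\lesssim\gamma^l+2^l\gamma^j$. Taking $j$ maximal and $l$ a small multiple of $j$ gives \eqref{holder}.

We may assume that $J_0$ contains a fixed interval about $0$ for all parameters in $K$. Pushing this interval forward by $f_a^n$ and $f_{a'}^n$, with $n\equiv i\pmod p$, bounds the left side of \eqref{whitney} by $O(\|\phi\|_{\rm Lip}(\gamma^n+4^n|a-a'|))$. Take $n$ to be a small multiple of $\log(1/|a-a'|)$.
\end{proof}

\begin{lemma}\label{avoid}
For almost every $a\in\cS\cap\Lambda$ there is $\kappa$ such that $|c_k(a)-y(a)|\gtrsim k^{-\kappa}$ for all $k\ge1$.
\end{lemma}

\begin{proof}
For the starting point $0$ no parameter is flat, since $c_n'(a)$ grows exponentially. So Lemma \ref{transfer} applies to the functions $c_k$, on sets $K$ covering almost all parameters. Take $\kappa=2/\eta$ and $m=k-\lfloor\sqrt k\rfloor$. On $Q\in\cQ_m$, use a Lipschitz cut-off equal to $1$ on $B(y(a_Q),2k^{-\kappa})$ and to $0$ outside $B(y(a_Q),3k^{-\kappa})$. By \eqref{holder}, the set of $a\in K$ with $|c_k(a)-y(a)|<k^{-\kappa}$ has outer measure $O(k^{-2})$. This deals with all large $k$. For each remaining $k$, the analytic function $c_k-y$ has only finitely many zeros in $\Lambda$.
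\end{proof}

\begin{lemma}\label{balls}
Suppose that $y=y(a)$ lies in $J=J_i$ and satisfies the bound of Lemma \ref{avoid}. Write $g=f^p$, $\nu=\nu_i$ and $B_r=B(y,r)$. There are $h\in(0,\infty)$ and $\theta_1\in(0,1)$ such that, for small $r$,
\begin{gather}
\nu(E)=h|E|+O(r^{3/2})\qquad(E\subset B_r\text{ Borel}),\label{density}\\
|\nu(B_s\cap g^{-k}B_t)-\nu(B_s)\nu(B_t)|\lesssim r\theta_1^k\qquad(s,t\le r,\ k\ge0).\label{cov}
\end{gather}
\end{lemma}

\begin{proof}
Choose $R_n\asymp n^{-\kappa}$, $R_n\le\delta$, such that $\D(y,R_n)$ contains none of $c_1(a),\dots,c_{pn+2p}(a)$. This disc avoids $\partial J$, $g^n(\partial J)$ and the critical values of $g^n$. So every component of $J\cap g^{-n}B_{R_n}$ is mapped diffeomorphically onto $B_{R_n}$, and the inverse extends univalently to the disc.

Let $u_n$ be the density of the image under $g^n$ of the uniform law on $J$. By Koebe's theorem, $u_n=u_n(y)(1+O(r/R_n))$ on $B_r$ for $r\le R_n/2$. In particular $u_n(y)\lesssim1/R_n$. Condition IV now gives
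\[
\nu(E)=u_n(y)|E|+O(r^2n^{2\kappa}+\gamma^n)\qquad(E\subset B_r).
\]
Taking $E=B_r$ and $r=\gamma^{n/2}$ shows that $|u_{n+1}(y)-u_n(y)|\lesssim n^{2\kappa}\gamma^{n/2}$. So $u_n(y)$ converges exponentially fast to some $h$. The choice $n=\lceil\log^2r\rceil$ gives \eqref{density}, and $h>0$ because the density of $\nu$ is bounded below.

If $r\ge\theta^{k/2}$, then \eqref{cov} follows from \eqref{mix}. For $k=0$ it follows from \eqref{density}. Suppose that $k\ge1$ and $r<\theta^{k/2}$. Then $k\lesssim\log(1/r)$, so $r\le R_k/2$. By Condition III, the components of $J\cap g^{-k}B_{R_k}$ have length $O(\gamma^k)$. Those which meet $B_r$ therefore have total length $O(r+\gamma^k)$. By Koebe's theorem, $g^{-k}B_r$ occupies a proportion $O(r/R_k)$ of each. Hence, by \eqref{density},
\[
\nu(B_r\cap g^{-k}B_r)+\nu(B_r)^2\lesssim rk^\kappa(r+\gamma^k)+r^{3/2}.
\]
Since $r<\theta^{k/2}$, this proves \eqref{cov}.
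\end{proof}

\subsection{Completing the proof of Theorem \ref{main}}

\subsubsection{Equidistribution}
Let $\phi$ be bounded and Lipschitz on $\R$. Apply Proposition \ref{variance} with $w_n=1$ and
\[
\phi_n(a,z)=\frac1p\sum_{j=0}^{p-1}\phi(f_a^jz)-\int\phi\,d\mu_a.
\]
This function has mean zero for every $\nu_i$. Hypothesis (a) follows from \eqref{whitney}. Hypothesis (b) follows from \eqref{mix}, on writing a Lipschitz function as an integral of indicators of intervals. Thus, almost everywhere,
\begin{equation}\label{birkhoff}
\sum_{n\le N}\phi(x_n(a))=N\int\phi\,d\mu_a+O(\cE(N)).
\end{equation}
A countable family of $\phi$ which is dense in $C([-2,2])$ gives (i). In particular the orbit enters $A_a$, so the class $\cN$ in (ii) is well defined.

\subsubsection{Counting}
We may assume that Lemma \ref{balls} applies to all $a\in K$, with the same $i$ and uniform constants, and that $\cN$ does not depend on $a$. By \eqref{density}, the limit $h_a(y(a))$ exists and equals $h/p$. After subdividing $K$, there is a single Lipschitz function $\xi:\R\to[0,1]$ which, for every $a\in K$, equals $1$ on $J_i$ and $0$ on the rest of $A_a$.

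Put $q=2/\eta$, $r_n^+=\psi(n)$ and $r_n^-=\psi(n)-n^{-q}$, and define
\[
\chi_n^\pm(a,z)=n^q\int_{r_n^\pm}^{r_n^\pm+n^{-q}}\mathbf 1_{\{|z-y(a)|<r\}}\,dr.
\]
These functions are $n^q$-Lipschitz in $z$, and $\chi_n^-\le\mathbf 1_{B(y(a),\psi(n))}\le\chi_n^+$. For large $n$ they are supported in $J_i$. By \eqref{holder},
\begin{equation}\label{means}
\int\chi_n^\pm\,d\nu_i=p\,\mu_a\big(B(y(a),\psi(n))\big)+O(n^{-2}).
\end{equation}
Fix a sign. For large $n\in\cN$ take
\[
\phi_n=\chi_n^\pm-\xi\int\chi_n^\pm\,d\nu_i,\qquad w_n=\psi(n)+n^{-2}.
\]
For all other $n$ take $\phi_n=0$ and $w_n=n^{-2}$.

Hypothesis (a) of Proposition \ref{variance} follows from \eqref{density} and \eqref{whitney}. Each $\phi_n$ has mean zero on $J_i$ and vanishes on the other components of $A_a$. So (b) follows by integrating \eqref{cov} over the two radii.

For large $n\in\cN$ we have $\xi(x_n(a))=1$. For large $n\notin\cN$ we have $|x_n(a)-y(a)|\ge\psi(n)$. Hence Proposition \ref{variance} and \eqref{means}, for the two signs, give the upper and lower bounds in (ii). \qed

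\section{Applications}

\subsection{Recurrence of a given point}

\begin{lemma}\label{rational}
A rational function $x$ is passive at no parameter satisfying Conditions I and II.
\end{lemma}

\begin{proof}
Let $\mathcal O$ be the set of $b\in\C$ for which the critical orbit of $f_b$ is unbounded. It is open and connected. Over $\mathcal O$, the points with bounded orbit form a Cantor set $\mathcal J_b$, which locally moves holomorphically.

Suppose that $x$ is passive at $a$. Since $c_n'(a)$ is unbounded, every neighbourhood of $a$ meets $\mathcal O$. Thus $x(b)\in\mathcal J_b$ on some disc in $\mathcal O$. As $\mathcal J_b$ is totally disconnected, $x$ follows the holomorphic motion on this disc. By analytic continuation, $x(b)\in\mathcal J_b$ for all large $b$. But points $z\in\mathcal J_b$ satisfy $|z|\sim|b|^{1/2}$ as $b\to\infty$, and no rational function grows at this rate.
\end{proof}

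\begin{proof}[Proof of Corollary \ref{cor}]
If $x\notin I_a$, the orbit escapes to infinity. On the interval of parameters with $x\in I_a$, apply Theorem \ref{main} and Lemma \ref{rational} to the constant functions $x=y$. This gives equidistribution. If $x\notin A_a$, the orbit eventually stays in the closed set $A_a$, so $a\notin R(x,\psi)$. If $x\in A_a$, then $\cN=p\N$, and monotonicity gives
\[
p\sum_{n\in\cN,\,n\le N}\psi(n)=\sum_{n\le N}\psi(n)+O(1).
\]
The remaining assertions follow from part (ii) of the theorem.
\end{proof}

\subsection{The critical point}

The critical point always belongs to the attractor. Taking $x=y=0$, we obtain the exact form of the recurrence statements in Theorems \ref{tAM} and \ref{tBy}, with no monotonicity assumption.

\begin{theorem}
Let $\psi\ge0$ tend to zero. For almost every $a\in\cS$,
\[
|f_a^n(0)|<\psi(n)\ \text{for infinitely many }n\quad\Longleftrightarrow\quad\sum_{n=1}^\infty\psi(p(a)n)=\infty.
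\]
In particular, for almost every $a\in\cS$ and every $\eps>0$,
\[
\liminf_{n\to\infty}\,n\log n\,|f_a^n(0)|=0,\qquad\lim_{n\to\infty}n(\log n)^{1+\eps}|f_a^n(0)|=\infty.
\]
\end{theorem}

The first of these two limits settles the case left open in \cite{By}.

\subsection{Shrinking targets and Birkhoff sums}

The starting point and the target may be chosen independently. Theorem \ref{main}, Lemma \ref{rational} and \eqref{birkhoff} give the following statement.

\begin{theorem}
Let $x,y\in\R$, let $\phi$ be bounded and Lipschitz, and let $\psi$ be non-increasing with limit zero. For almost every $a\in\cS$ with $x\in I_a$,
\[
\sum_{n\le N}\phi(f_a^nx)=N\int\phi\,d\mu_a+O(N^{1/2}\log^2N).
\]
If moreover $y\in A_a$, then $|f_a^n(x)-y|<\psi(n)$ for infinitely many $n$ if and only if $\sum\psi(n)=\infty$.
\end{theorem}

\end{document}
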